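\documentclass[envcountsame,a4paper]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\VCSP}{\mathrm{VCSP}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dom}{\mathop{\mathrm{dom}}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\Lb}{\mathrm{Lb}}
\renewcommand{\phi}{\varphi}

\begin{document}
\pagestyle{plain}

\title{General-Valued CSP in Strongly Polynomial Time:\\ Doing Without Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Every valued constraint satisfaction problem (VCSP) over a finite domain is either tractable or NP-hard. The published algorithm that covers the whole tractable side calls a general linear programming solver, although the classical tractable cases, such as submodular minimisation, can be solved combinatorially. We give a combinatorial, strongly polynomial algorithm for every tractable language, including those that mix hard and soft constraints. On an instance with $m$ terms, it makes $O(m^2\log m)$ additions, subtractions and comparisons of costs, and $O(m^2)$ feasibility tests. The remaining work consists of graph search and a local search that moves tokens. It takes $O(m^9)$ steps on $O(\log m)$-bit integers and uses linear space. The proof rests on a new structure theorem: the rational functions on a finite algebra with an idempotent cyclic operation form a direct sum indexed by the congruences of the algebra. This reduces the equations of the basic LP relaxation to connectivity in a graph. It also yields a polynomial error bound for that relaxation, which holds for exactly the algebras on the tractable side of the CSP dichotomy.
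\end{abstract}

\section{Introduction}

This paper is about algorithms for the \emph{valued constraint satisfaction problem} (VCSP). The task is to minimise a function of many finite-domain variables which is presented as a sum of terms, each depending on a few of them. A term may take the value $\infty$, so both feasibility and optimisation can be expressed.

\begin{definition}
Let $D$ be a finite set, and let $\Gamma$ be a set of functions $D^j\to\Q\cup\{\infty\}$ whose arities $j$ are at most some constant $k$. The problem $\VCSP(\Gamma)$ is as follows.
\begin{description}
\item[Instance:] A set $X$ of variables and a sum $f=\sum_c f_c$ of $m$ terms. Each term is a positive multiple of a member of $\Gamma$, applied to a list of variables, and is given by its table of values.
\item[Solution:] An assignment $x\in D^X$ with $f(x)<\infty$.
\item[Measure:] The value $f(x)$, which is to be minimised.
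\end{description}
\end{definition}

We call $\Gamma$ a \emph{language}. It is \emph{finite-valued} if $\infty$ does not occur, and we speak of \emph{general-valued} languages when we wish to stress that it may. The values $\{0,\infty\}$ give the ordinary CSP, and the values $\{0,1\}$ give {\sc Min CSP}.

In the early classifications, the tractable cases came with combinatorial algorithms. For soft constraints on two elements, the source of tractability is submodularity~\cite{CCJK}, for which such algorithms are well known~\cite{IFF,Schrijver}. Jonsson, Kuivinen and Thapper~\cite{JKT} classified {\sc Min CSP} on four elements and discovered a further source, the 1-defect chains. They solved these by nesting submodular and bisubmodular minimisation~\cite{MF}, extending a construction of Krokhin and Larose~\cite{KL}. They also observed that further classification would require minimisation algorithms for new structures.

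The classification was later completed by a different route. Thapper and \v{Z}ivn\'y~\cite{TZ}, building on~\cite{KTZ}, showed that a finite-valued language is either NP-hard or solved by the basic linear programming relaxation. Kozik and Ochremiak~\cite{KO} found the hardness condition for general-valued languages. Kolmogorov, Krokhin and Rol\'inek~\cite{KKR} proved that all remaining languages are solved by the same relaxation, once infeasible values have been removed. That removal takes polynomial time by the theorem of Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk}. Thus one tool replaced the separate algorithms, but the tool is a general LP solver. For example, Hirai's solution of the minimum $0$-extension problem~\cite{Hirai} depends on it, and the flow-based algorithms in that theory cover special subclasses~\cite{HiraiSurvey}. Strong polynomiality can be obtained from Tardos's theorem~\cite{Tardos}, which again uses an LP solver, together with exact linear algebra on long numbers.

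Our aim is to show that linear programming can be dispensed with on the entire tractable side. We prove (Theorem~\ref{thm:main}) that every tractable general-valued language is solved by an algorithm which makes $O(m^2\log m)$ additions, subtractions and comparisons of costs, $O(m^9)$ steps on $O(\log m)$-bit integers, and $O(m^2)$ calls to a tractable ordinary CSP. It stores $O(m)$ numbers and solves no system of linear equations. The exponents do not depend on the language. The algorithm is fully combinatorial in the sense that Iwata~\cite{Iwata} used for submodular minimisation. It applies to submodular terms over any finite lattice, to skew bisubmodular terms~\cite{HKP} and to $0$-extension on any fixed orientable modular graph. It applies equally when costs are combined with any hard constraints that preserve tractability.

The outer loop follows the variable-fixing principle of Tardos~\cite{Tardos}: normalise the costs, round them, solve the result approximately, and discard an option that no optimal solution uses. Dadush, Natura and V\'egh~\cite{DNV} and Cole et al.~\cite{CHTV} have developed this principle for approximate and first-order solvers. Their bounds depend on the conditioning of the constraint matrix, and the basic relaxation has exponentially ill-conditioned faces even on a two-element domain (Example~\ref{ex:adder}). We show that the algorithm can be confined to faces which are closed under polymorphisms and spanned locally by actual solutions, and that these faces are well conditioned.

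The reason is algebraic. Section~\ref{sec:dec} states a decomposition theorem for functions on an algebra with a cyclic operation. In Section~\ref{sec:graph} we use it to build a graph whose connected components describe all the linear equations of the relaxation. This graph provides both the normalisation and a polynomial error bound. Section~\ref{sec:tokens} turns the error bound into an approximation algorithm. That algorithm is a local search on a quadratic potential, an idea that we take from the multicommodity flow algorithm of Awerbuch and Leighton~\cite{AL}. The parts are assembled in Section~\ref{sec:main}, and the decomposition theorem is proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prel}

The language $\Gamma$ is fixed. All constants, including those hidden by $O(\cdot)$, depend only on $\Gamma$. We assume that each variable occurs in some term and that no term repeats a variable. The second assumption is harmless, since identifying arguments of a function preserves the inequalities (\ref{eq:fpol}) below, and we use nothing else about the terms.

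\subsection{Fractional polymorphisms and closed sets}

Let $\dom h$ be the set of tuples on which $h$ is finite. Operations on $D$ act on tuples coordinatewise. A $q$-ary \emph{fractional polymorphism} of $\Gamma$ is a probability distribution $\omega$ on operations $g:D^q\to D$ such that
\begin{equation}\label{eq:fpol}
\sum_{g:\,\omega(g)>0}\omega(g)\,h(g(t_1,\dots,t_q))\le\frac1q\sum_{j=1}^q h(t_j)
\end{equation}
for all $h\in\Gamma$ and $t_1,\dots,t_q\in\dom h$. An operation $g$ is \emph{idempotent} if $g(a,\dots,a)=a$ for all $a$. It is \emph{cyclic} if its arity is at least two and it is invariant under cyclic shifts of its arguments. We apply these adjectives to $\omega$ when they hold for every operation in its support. We call $\Gamma$ \emph{cyclic} if it has an idempotent cyclic fractional polymorphism.

\begin{theorem}[\cite{KO}; see also {\cite[Section~2]{KKR}}]\label{thm:KO}
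Let $\Gamma$ be finite. Either $\VCSP(\Gamma)$ is NP-hard, or there is a set $D'\subseteq D$ such that the restriction of $\Gamma$ to $D'$ is cyclic and every feasible instance has an optimal solution with values in $D'$.
\end{theorem}

From now on $\Gamma$ is cyclic. Let $\mathbf D$ be the algebra on $D$ whose operations are all those occurring in the supports of idempotent fractional polymorphisms of $\Gamma$. A set $R\subseteq D^j$ is \emph{closed} if these operations preserve it, and $\langle R\rangle$ is the least closed set containing $R$. Singletons are closed, and so is $\dom h$ for $h\in\Gamma$. We regard each nonempty closed set as an algebra.

Let $\Delta$ be the finite set of closed relations of arity at most $k$. A \emph{feasibility test} decides an instance of $\CSP(\Delta)$ with $O(m)$ constraints. Since $\Delta$ has a cyclic polymorphism, such a test takes polynomial time~\cite{Bulatov,Zhuk}.

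\subsection{Restrictions and the basic relaxation}

The \emph{nodes} of an instance are its variables and its terms. Their number $n$ is at most $(k+1)m$. There is an \emph{arc} $e=(c,i)$ whenever the variable $i$ occurs in the term $c$, and $\pi_e$ denotes the projection of the tuples of $c$ onto $i$. Let $E$ be the set of arcs, so $|E|\le km$. An assignment $x$ gives each node $v$ a \emph{label} $x_v$, which is an element of $D$ for a variable and a tuple for a term.

\begin{definition}
A \emph{restriction} $S$ consists of closed sets $S_i\subseteq D$ for the variables and closed sets $S_c\subseteq\dom f_c$ for the terms. Let $\Sol(S)$ be the set of assignments $x$ with $x_v\in S_v$ for all nodes $v$. We call $S$ \emph{minimal} if $\Sol(S)\neq\emptyset$ and $S_v=\{x_v\mid x\in\Sol(S)\}$ for all $v$.
\end{definition}

If $\Sol(S)\ne\emptyset$, then $O(m)$ feasibility tests suffice to make $S$ minimal without changing $\Sol(S)$: test each label of each node. The same number suffices to find a member of $\Sol(S)$, by fixing the variables in turn. If $S$ is minimal, then each $\pi_e:S_c\to S_i$ is a surjective homomorphism.

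A \emph{cost vector} on $S$ is a family $s$ of functions $s_v:S_v\to\Q$. We write
\[
s(x)=\sum_v s_v(x_v),\qquad \|s\|=\sum_v\max_{a\in S_v}|s_v(a)|,\qquad \Opt(S,s)=\min_{x\in\Sol(S)}s(x).
\]
The objective $f$ is a cost vector which vanishes on the variables. For a family $\lambda$ of signed measures $\lambda_v$ on the sets $S_v$, put $\langle\lambda,s\rangle=\sum_v\sum_a\lambda_v(a)s_v(a)$. We call $\lambda$ \emph{consistent} if every $\lambda_v$ has total mass one and $\pi_e\lambda_c=\lambda_i$ for every arc $e=(c,i)$. Here $\pi_e\lambda_c$ is the marginal of $\lambda_c$ at $i$. Members of $\Sol(S)$ give consistent families of point masses. The \emph{basic LP relaxation} minimises $\langle\lambda,f\rangle$ over nonnegative consistent families.

\begin{theorem}[\cite{KKR}]\label{thm:KKR}
Consider a feasible instance over a language with a cyclic fractional polymorphism. If each variable is constrained to the set of values that it takes in feasible solutions, then the basic LP relaxation has the same optimal value as the instance.
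\end{theorem}

We call a cost vector $s$ on $S$ \emph{faithful} if there are $\alpha>0$ and $\beta$ such that $\langle\lambda,s\rangle=\alpha\langle\lambda,f\rangle+\beta$ for all consistent $\lambda$. A faithful vector remains faithful on any smaller restriction.

\begin{corollary}\label{cor:tight}
If $S$ is minimal and $s$ is faithful, then $\langle\lambda,s\rangle\ge\Opt(S,s)$ for every nonnegative consistent $\lambda$.
\end{corollary}

\begin{proof}
It suffices to take $s=f$. Give each node $v$ the cost $\infty$ outside $S_v$. Since the sets $S_v$ are closed, the resulting functions still admit the idempotent cyclic fractional polymorphism of $\Gamma$. Since $S$ is minimal, Theorem~\ref{thm:KKR} applies. \qed
\end{proof}

We shall also use the standard reparametrisations of a cost vector, cf.~\cite{Werner}. Given a function $y_e:S_i\to\Q$ for each arc $e=(c,i)$, define $s^y$ by
\[
s^y_i=s_i+\sum_{e\text{ at }i}y_e,\qquad s^y_c=s_c-\sum_{e\text{ at }c}y_e\circ\pi_e .
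\]
For every family $\lambda$ we have
\begin{equation}\label{eq:repar}
\langle\lambda,s^y\rangle=\langle\lambda,s\rangle+\sum_{e=(c,i)}\langle\lambda_i-\pi_e\lambda_c,\,y_e\rangle .
\end{equation}
In particular $s^y(x)=s(x)$ for $x\in\Sol(S)$. Hence $\Lb(s^y)=\sum_v\min_a s^y_v(a)$ is a lower bound on $\Opt(S,s)$.

\section{Functions on an Algebra with a Cyclic Operation}\label{sec:dec}

Let $A$ be a finite algebra and let $\Con(A)$ be its lattice of congruences. For $\theta\in\Con(A)$, let $F_\theta\subseteq\Q^A$ be the space of functions that are constant on each class of $\theta$. We give $F_\theta$ the inner product in which the indicator functions of the classes are orthonormal. Let $W_\theta$ be the orthogonal complement of $\sum_{\phi>\theta}F_\phi$ in $F_\theta$. For the one-class congruence, $W_\theta$ is the space of constant functions.

\begin{theorem}\label{thm:dec}
If $A$ has an idempotent cyclic term operation, then
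\[
\Q^A=\bigoplus_{\theta\in\Con(A)}W_\theta .
\]
\end{theorem}

The proof is given in Section~\ref{sec:proof}. Two special cases are familiar. For the lattice $\{0,1\}^j$, this is the Fourier expansion of a function on the cube. For an abelian group, it groups the characters according to their kernels. Some hypothesis is needed: on a three-element set with no operations, the dimensions of the spaces $W_\theta$ add up to four.

Assume that $A$ satisfies the hypothesis. Each $u\in\Q^A$ has a unique expansion $u=\sum_\theta u_\theta$ with $u_\theta\in W_\theta$. For a class $a$ of $\theta$, let $\hat u(\theta,a)$ be the value of $u_\theta$ on $a$, and let $\chi_{\theta,a}$ be the orthogonal projection of the indicator of $a$ onto $W_\theta$. Writing $u_\theta$ as a combination of indicators and projecting gives
\begin{equation}\label{eq:expand}
u=\sum_{\theta,a}\hat u(\theta,a)\,\chi_{\theta,a}.
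\end{equation}
These coordinates are compatible with homomorphisms.

\begin{lemma}\label{lem:nat}
Let $\pi:A\to B$ be a surjective homomorphism and let $u\in\Q^B$. For every $\theta\in\Con(B)$ and every class $a$ of $\theta$,
\[
\chi_{\theta,a}\circ\pi=\chi_{\pi^{-1}\theta,\,\pi^{-1}a},\qquad
\widehat{u\circ\pi}\,(\pi^{-1}\theta,\pi^{-1}a)=\hat u(\theta,a).
\]
All other coefficients of $u\circ\pi$ are zero.
\end{lemma}

\begin{proof}
Composition with $\pi$ is an isometry from $F_\theta$ onto $F_{\pi^{-1}\theta}$. The congruences above $\pi^{-1}\theta$ are exactly the preimages of those above $\theta$. Hence the isometry maps $W_\theta$ onto $W_{\pi^{-1}\theta}$, which gives the first identity. It also shows that $\sum_\theta u_\theta\circ\pi$ is an expansion of $u\circ\pi$. The rest follows from the uniqueness of expansions. \qed
\end{proof}

We apply this to the closed subsets of $D^j$ for $j\le k$. There are finitely many of them. Their congruences, the functions $\chi_{\theta,a}$ and the linear maps $u\mapsto\hat u$ therefore form a finite table of rational constants, which is built into the algorithm.

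\section{A Graph of Congruence Classes}\label{sec:graph}

Let $S$ be a minimal restriction. We define a graph $G(S)$. Its vertices, called \emph{ports}, are the triples $p=(v,\theta,a)$, where $v$ is a node, $\theta\in\Con(S_v)$, and $a$ is a class of $\theta$. For each arc $e=(c,i)$ and each port $(i,\theta,a)$, there is an edge
\[
\bigl\{(i,\theta,a),\ (c,\pi_e^{-1}\theta,\pi_e^{-1}a)\bigr\}.
\]
Each node has $O(1)$ ports and each arc gives $O(1)$ edges, so $G(S)$ has size $O(m)$. A port is \emph{trivial} if its congruence has only one class. The ports of a connected component are either all trivial or all nontrivial. In each component $K$ we choose a root $p_K$.

For a port $p=(v,\theta,a)$ and a cost vector $s$, write $\hat s(p)=\widehat{s_v}(\theta,a)$. Let $\chi_p$ be the cost vector which equals $\chi_{\theta,a}$ at $v$ and is zero at the other nodes. Define
\[
\sigma_K(s)=\sum_{p\in K}\hat s(p),\qquad \mu(s)=\sum_{K\text{ nontrivial}}|\sigma_K(s)| .
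\]
The function $\mu$ is a seminorm. The next lemma shows that, up to constant factors, it is the least norm that can be reached by reparametrising and adding constants.

\begin{lemma}\label{lem:norm}
There are constants $C_1$ and $C_2$ such that the following hold.
\begin{enumerate}
\item $\mu(s)\le C_1\|s\|$ for every cost vector $s$.
\item $\mu(s)$ is unchanged by reparametrisation and by adding a constant to any $s_v$.
\item The vector $f^*=\sum_{K\text{ nontrivial}}\sigma_K(f)\,\chi_{p_K}$ is faithful, and it satisfies $\mu(f^*)=\mu(f)$ and $\|f^*\|\le C_2\,\mu(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\mu(s)\le\sum_p|\hat s(p)|$, and the maps $s_v\mapsto\widehat{s_v}$ come from a finite table.

(2) By Lemma~\ref{lem:nat}, the function $y_e$ adds $\widehat{y_e}(\theta,a)$ to the coefficient at $(i,\theta,a)$. It subtracts the same amount at the other end of the corresponding edge, and it changes nothing else. Thus each $\sigma_K$ is preserved. A constant affects only the coefficient at a trivial port.

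(3) By (\ref{eq:expand}), $f=\sum_p\hat f(p)\chi_p$. If $p$ and $p'$ are adjacent, then Lemma~\ref{lem:nat} shows that $\chi_p-\chi_{p'}$ is a reparametrisation of the zero vector. We can therefore move each summand along a path to the root of its component. The trivial components contribute only constants. So $f^*$ arises from $f$ by reparametrising and subtracting constants. It is faithful by (\ref{eq:repar}), and $\mu(f^*)=\mu(f)$ by (2). The last bound holds because the vectors $\chi_p$ have bounded norm. \qed
\end{proof}

The same graph lets us repair a family of distributions that is only approximately consistent. Put
\[
\eta(\lambda)=\sum_{e=(c,i)}\|\lambda_i-\pi_e\lambda_c\|_1 .
\]

\begin{proposition}\label{prop:error}
Let $S$ be minimal, and let $\lambda$ be a family of probability distributions on the sets $S_v$. There is a nonnegative consistent family $\lambda'$ such that
\[
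\|\lambda'_v-\lambda_v\|_1=O(m\,\eta(\lambda))\qquad\text{for every node }v.
\]
Consequently, every faithful $s$ satisfies
\[
\langle\lambda,s\rangle\ge\Opt(S,s)-O(m\,\eta(\lambda)\,\|s\|).
\]
\end{proposition}

\begin{proof}
Write $\eta=\eta(\lambda)$ and $z(p)=\langle\lambda,\chi_p\rangle$. If the edge $\{p,p'\}$ comes from the arc $e=(c,i)$, then $|z(p)-z(p')|=O(\|\lambda_i-\pi_e\lambda_c\|_1)$ by Lemma~\ref{lem:nat}. Put $\bar z(p)=z(p_K)$ for $p\in K$. A simple path from $p$ to $p_K$ uses $O(1)$ edges from each arc, so $|z(p)-\bar z(p)|=O(\eta)$. On trivial ports, $z=\bar z=1$.

Define a signed measure $\bar\lambda_v$ on $S_v$ by
\[
\langle\bar\lambda_v,u\rangle=\sum_{\theta,a}\hat u(\theta,a)\,\bar z(v,\theta,a)\qquad(u\in\Q^{S_v}).
\]
Taking $u=1$ shows that its total mass is one. Since $\bar z$ agrees on the two ends of each edge, Lemma~\ref{lem:nat} gives $\langle\bar\lambda_c,u\circ\pi_e\rangle=\langle\bar\lambda_i,u\rangle$ for each arc $e=(c,i)$ and each $u$. Hence $\bar\lambda$ is consistent. By (\ref{eq:expand}), the displayed formula with $z$ in place of $\bar z$ defines $\lambda_v$. Therefore $\|\bar\lambda_v-\lambda_v\|_1\le C\eta$ for some constant $C$.

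It remains to remove the negative entries. For each node $v$ and each $a\in S_v$, choose $x\in\Sol(S)$ with $x_v=a$. This gives a list of $M=O(m)$ assignments. Their average $\nu$ is consistent, and all its entries are at least $1/M$. Let $\gamma=C\eta M$ and $\lambda'=(\bar\lambda+\gamma\nu)/(1+\gamma)$. Then $\lambda'$ is consistent and nonnegative, and $\|\lambda'_v-\lambda_v\|_1\le C\eta+2\gamma=O(m\eta)$. The last assertion follows by applying Corollary~\ref{cor:tight} to $\lambda'$. \qed
\end{proof}

\section{Approximation by Moving Tokens}\label{sec:tokens}

We now approximate the optimum when the costs are small integers. Let $S$ be minimal, and let $r$ be an integer cost vector on $S$. Place $Q$ tokens on the labels of each node $v$, and let $\tau_v(a)$ be the number of tokens on $a\in S_v$. Each arc $e=(c,i)$ then has an \emph{imbalance}
\[
y_e=\tau_i-\pi_e\tau_c ,
\]
which is an integer function on $S_i$. We use the imbalances as a reparametrisation of $r$. Let $\deg v\ge1$ be the number of arcs at $v$.

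\begin{description}
\item[Start:] For a given $x\in\Sol(S)$, put all tokens of each node $v$ on $x_v$.
\item[Move:] If $\tau_v(a)>0$ and $r^y_v(a)-r^y_v(b)\ge2\deg v$, move one token of $v$ from $a$ to $b$, and update $y$.
\item[Stop:] When no move is possible, return $y$.
\end{description}

\begin{proposition}\label{prop:tokens}
There are integer constants $C_0$ and $C_3$ with the following property. Let $S$ be minimal, let $s$ be faithful, and let $r=\lfloor s\rfloor$ entrywise. Suppose that $\|r\|\le U$, where $U\ge m$ is an integer. With $Q=C_3m^2U^2$, the procedure stops after $O(m^2U^3)$ steps, stores $O(m)$ integers of $O(\log U)$ bits, and returns $y$ such that
\[
\Opt(S,s)-C_0m\ \le\ \Lb(r^y)\ \le\ \Opt(S,s).
\]
\end{proposition}

\begin{proof}
Write $\|y\|_2^2=\sum_e\|y_e\|_2^2$, and consider the potential
\[
\Phi=\langle\tau,r\rangle+\tfrac12\|y\|_2^2 .
\]
Moving a token of $v$ from $a$ to $b$ changes each $y_e$ at $v$ by a vector of squared length at most two. Expanding the squares shows that $\Phi$ changes by at most $r^y_v(b)-r^y_v(a)+\deg v$. So each move at $v$ decreases $\Phi$ by at least $\deg v$. At the start $y=0$ and $\Phi\le QU$, and at all times $\Phi\ge-QU$.

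We store $\tau$, $y$, $r^y$ and a list of the nodes at which a move is possible. A move at $v$ affects these data only at $v$, its arcs and its neighbours, so it takes $O(\deg v)$ steps. The total is $O(QU)=O(m^2U^3)$. The entries of $\tau$ and $y$ are at most $Q$ in absolute value, which gives the space bound.

The upper bound on $\Lb(r^y)$ holds because $r\le s$. For the lower bound, let $\lambda=\tau/Q$ at termination. Every token of $v$ lies on a label whose $r^y$-cost is within $2\deg v$ of the minimum. By (\ref{eq:repar}),
\[
\Lb(r^y)+4|E|\ \ge\ \langle\lambda,r^y\rangle\ =\ \langle\lambda,r\rangle+\|y\|_2^2/Q .
\]
We have $\langle\lambda,r\rangle\ge\langle\lambda,s\rangle-n$ and $\|s\|\le U+n=O(U)$. By the Cauchy--Schwarz inequality, $\eta(\lambda)=O(\sqrt m\,\|y\|_2/Q)$. Proposition~\ref{prop:error} now gives a constant $C$, independent of $Q$ and $U$, such that
\begin{align*}
\Lb(r^y)&\ge\Opt(S,s)-n-4|E|+\frac{\|y\|_2^2-Cm^{3/2}U\,\|y\|_2}{Q}\\
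&\ge\Opt(S,s)-n-4|E|-\frac{C^2m^3U^2}{4Q}.
\end{align*}
Take $C_3\ge C^2/4$. The last term is then at most $m$, and $C_0=5k+2$ suffices. \qed
\end{proof}

\section{An Algorithm for All Tractable Languages}\label{sec:main}

It is not enough to find a useless label and delete it, because the remaining labels need not form a closed set. We shall instead keep the labels that are nearly optimal, together with everything they generate. The following lemma shows that this loses only a constant factor. Let $\Opt$ denote the optimal value of the whole instance.

\begin{lemma}\label{lem:closure}
There is a constant $C_4$ with the following property. Let $S$ be a restriction, $v$ a node, $R\subseteq S_v$ and $\delta\ge0$. Suppose that each $a\in R$ equals $x_v$ for some $x\in\Sol(S)$ with $f(x)\le\Opt+\delta$. Then each $a\in\langle R\rangle$ equals $x_v$ for some $x\in\Sol(S)$ with $f(x)\le\Opt+C_4\delta$.
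\end{lemma}

\begin{proof}
Let $g$ lie in the support of a $q$-ary idempotent fractional polymorphism $\omega$. Let $x^1,\dots,x^q\in\Sol(S)$ have cost at most $\Opt+\delta'$. Then $g(x^1,\dots,x^q)\in\Sol(S)$, because the sets $S_v$ are closed. Sum (\ref{eq:fpol}) over the terms, and use that every assignment costs at least $\Opt$. This gives
\[
f(g(x^1,\dots,x^q))-\Opt\le\delta'/\omega(g).
\]
Each $a\in\langle R\rangle$ is obtained from $R$ by finitely many applications of such operations. There are only finitely many pairs $(R,a)$, so we may fix one derivation for each pair and let $C_4$ be the largest resulting factor. \qed
\end{proof}

Fix an integer $\Lambda\ge C_1(k+1)\bigl((2C_4+1)C_0+2\bigr)$, and put $B=\Lambda m^2$. The algorithm starts with $S_i=D$ and $S_c=\dom f_c$. If $\Sol(S)$ is empty, it reports infeasibility. Otherwise it repeats the following round.

\begin{enumerate}
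\item Make $S$ minimal. Find the components of $G(S)$, and compute $\mu(f)$ and $f^*$. If $\mu(f)=0$, return any member of $\Sol(S)$.
\item Compute $r=\lfloor s\rfloor$, where $s=Bf^*/\mu(f)$.
\item Run the token procedure on $S$ and $r$, obtaining $y$. Choose a node $v$ and a label $a^*\in S_v$ which maximise the \emph{slack} $r^y_v(a^*)-\min r^y_v$.
\item For each $a\in S_v$, let $S^a$ be obtained from $S$ by replacing $S_v$ with $\{a\}$ and making the result minimal. Run the token procedure on $S^a$ and $r$, and let $\ell(a)$ be the lower bound that it produces.
\item Let $R=\{a\in S_v\mid\ell(a)\le\min\ell+C_0m\}$, and replace $S_v$ with $\langle R\rangle$.
\end{enumerate}

The vector $s$ is used only in the analysis. Note that $\Sol(S^a)\neq\emptyset$ in Step~4, since $S$ is minimal.

\begin{proposition}\label{prop:round}
Suppose that $\Sol(S)$ contains all optimal solutions at the beginning of a round. If the round returns an assignment, then that assignment is optimal. Otherwise $\Sol(S)$ still contains all optimal solutions at the end of the round, and $S_v$ has become strictly smaller.
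\end{proposition}

\begin{proof}
If $\mu(f)=0$, then the zero vector is faithful by Lemma~\ref{lem:norm}(3). So $f$ is constant on $\Sol(S)$, and every member is optimal.

Assume that $\mu(f)>0$. Then $s$ is faithful and $\mu(s)=B$. Put $o=\Opt(S,s)$ and $o(a)=\Opt(S^a,s)$, so that $o=\min_a o(a)$. By Proposition~\ref{prop:tokens},
\[
o(a)-C_0m\le\ell(a)\le o(a),\qquad\text{and hence}\qquad o-C_0m\le\min\ell\le o .
\]
If $x$ is optimal, then $\ell(x_v)\le o\le\min\ell+C_0m$, so $x_v\in R$. Thus no optimal solution is lost.

Each $a\in R$ satisfies $o(a)\le\ell(a)+C_0m\le o+2C_0m$. On $\Sol(S)$, the function $s-o$ is a positive multiple of $f-\Opt$. Lemma~\ref{lem:closure} therefore gives
\begin{equation}\label{eq:small}
o(a)\le o+2C_4C_0m\qquad\text{for all }a\in\langle R\rangle .
\end{equation}

We show that $a^*$ violates this inequality. Let $d$ be the cost vector of slacks, so that $d_w=r^y_w-\min r^y_w$ for each node $w$. By Lemma~\ref{lem:norm} and $\|s-r\|\le n$,
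\[
C_1\|d\|\ \ge\ \mu(d)=\mu(r)\ \ge\ \mu(s)-\mu(s-r)\ \ge\ B-C_1n .
\]
Since $d_v(a^*)$ is the largest slack and $n\le(k+1)m$,
\[
d_v(a^*)\ \ge\ \frac{\|d\|}{n}\ \ge\ \frac{B}{C_1n}-1\ >\ (2C_4+1)C_0m .
\]
Every $x\in\Sol(S)$ with $x_v=a^*$ now satisfies
\[
s(x)\ \ge\ r(x)=r^y(x)\ \ge\ \Lb(r^y)+d_v(a^*)\ >\ o+2C_4C_0m .
\]
By (\ref{eq:small}), $a^*\notin\langle R\rangle$. \qed
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a cyclic language of bounded arity. There is a deterministic algorithm that solves each instance of $\VCSP(\Gamma)$ with $m$ terms using
\begin{enumerate}
\item $O(m^2\log m)$ additions, subtractions and comparisons of costs;
\item $O(m^9)$ steps on integers of $O(\log m)$ bits; and
\item $O(m^2)$ feasibility tests.
\end{enumerate}
Outside the feasibility tests, it stores $O(m)$ such integers and $O(m)$ costs. Each stored cost is an integer combination of input costs with coefficients bounded by a polynomial in $m$.
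\end{theorem}

\begin{proof}
Initially $\sum_v|S_v|=O(m)$. By Proposition~\ref{prop:round}, the algorithm is correct and has $O(m)$ rounds.

In each round, $O(1)$ restrictions are made minimal and $O(1)$ starting assignments are found. This takes $O(m)$ feasibility tests. By Lemma~\ref{lem:norm}(3), $\|r\|\le C_2B+n$, so we can use Proposition~\ref{prop:tokens} with $U=O(m^2)$. Each of the $O(1)$ runs of the token procedure then takes $O(m^8)$ steps.

Costs are handled only in Steps~1 and~2, and each round starts again from the input tables. We clear the denominators of the finite table of Section~\ref{sec:dec} once and for all. A fixed multiple of each of the numbers $\sigma_K(f)$, $\mu(f)$ and $f^*_v(a)$ can then be computed with $O(m)$ additions, subtractions and comparisons in total. Each entry of $r$ is an integer of absolute value $O(m^2)$. It is found by long division, using repeated doubling, in $O(\log m)$ further operations of the same kinds. The claims about storage and coefficients follow from this description and Proposition~\ref{prop:tokens}. \qed
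\end{proof}

\begin{corollary}
Let $\Gamma$ be any finite general-valued language. Either $\VCSP(\Gamma)$ is NP-hard, or, after restricting the domain, it is solved in strongly polynomial time by the algorithm of Theorem~\ref{thm:main}. If $\Gamma$ is finite-valued, then the feasibility tests can be answered by singleton arc consistency, within the same time and space bounds.
\end{corollary}

\begin{proof}
The first statement follows from Theorems~\ref{thm:KO} and~\ref{thm:main} and the polynomial-time algorithms of~\cite{Bulatov,Zhuk}, which never see the costs.

Let $\Gamma$ be finite-valued. By~\cite{TZ,KTZ}, either $\VCSP(\Gamma)$ is NP-hard, or the restriction of $\Gamma$ to its core has idempotent fractional polymorphisms of every arity whose operations are invariant under all permutations of their arguments. In the latter case $\Delta$ has weak near-unanimity polymorphisms of every arity at least three, so it has bounded width~\cite{MM,BK14}. Singleton arc consistency therefore decides $\CSP(\Delta)$~\cite{Kozik}. Its direct implementation takes $O(m^3)$ steps and linear space, so all the tests together take $O(m^5)$ steps. \qed
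\end{proof}

\section{Proof of Theorem~\ref{thm:dec}}\label{sec:proof}

We first obtain two term operations which have different arities but behave in the same way on nearly constant inputs.

\begin{lemma}\label{lem:two}
Let $A$ be a finite algebra with an idempotent cyclic term operation. Then $A$ has idempotent term operations $w$ and $w'$ of different arities, and a binary term operation $t$, with the following property. If one argument of $w$ or of $w'$ is $a$ and all the others are $b$, then the value is $t(a,b)$.
\end{lemma}

\begin{proof}
Let $g_1$ be the cyclic operation and let $q\ge2$ be its arity. Define $g_{j+1}$, of arity $q^{j+1}$, by applying $g_j$ to $q$ disjoint blocks of arguments and then applying $g_1$ to the results. Put $t_1(a,b)=g_1(a,b,\dots,b)$ and $t_{j+1}(a,b)=t_1(t_j(a,b),b)$. By induction, $g_j$ takes the value $t_j(a,b)$ whenever one argument is $a$ and the others are $b$. There are finitely many binary operations on $A$, so $t_j=t_{j'}$ for some $j<j'$. Take $w=g_j$ and $w'=g_{j'}$. \qed
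\end{proof}

Let $\Q[A]$ be the vector space with basis $A$, regarded as the dual of $\Q^A$. We extend term operations to $\Q[A]$ multilinearly. For $\phi\in\Con(A)$, let $Z_\phi$ be the annihilator of $F_\phi$. It is the kernel of the natural map $\Q[A]\to\Q[A/\phi]$, and it is spanned by the differences $a-a'$ with $(a,a')\in\phi$. Since $\phi$ is a congruence, every term operation $w$ satisfies
\begin{equation}\label{eq:ideal}
w(\xi_1,\dots,\xi_q)\in Z_\phi\qquad\text{whenever some }\xi_j\in Z_\phi .
\end{equation}
For a set $T$ of congruences, put $Z_T=\bigcap_{\phi\in T}Z_\phi$, with $Z_\emptyset=\Q[A]$.

Fix $\theta\in\Con(A)$. Let $B=A/\theta$, and let $\pi:\Q[A]\to\Q[B]$ be the natural map. For $\phi\in\Con(A)$, write $\bar\phi=(\theta\vee\phi)/\theta\in\Con(B)$. Let $Y_\phi=Z_{\bar\phi}\subseteq\Q[B]$, and define $Y_T$ by intersection as above. The main step is the following lifting property.

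\begin{lemma}\label{lem:lift}
Assume that $A$ has an idempotent cyclic term operation and that the conclusion of Theorem~\ref{thm:dec} holds for $B$. Then $Y_T\subseteq\pi(Z_T)$ for every $T\subseteq\Con(A)$.
\end{lemma}

\begin{proof}
We use induction on $|T|$. The case $T=\emptyset$ holds because $\pi$ is surjective. Let $T=\{\phi\}$. The congruence $\bar\phi$ is the transitive closure of the image of $\phi$ in $B$. Hence each difference $b-b'$ with $(b,b')\in\bar\phi$ is a telescoping sum of images of elements of $Z_\phi$.

Now let $|T|\ge2$, and put $M=\pi(Z_T)$. Choose a basis of $\Q^B$ which is a union of bases of the spaces $W_\psi$, $\psi\in\Con(B)$. Since $F_\psi=\sum_{\psi'\ge\psi}W_{\psi'}$, each $F_\psi$ is spanned by a subset of this basis. Let $\mathcal E$ be the dual basis of $\Q[B]$. Then each $Y_\phi$ is spanned by a subset of $\mathcal E$. The \emph{type} of $e\in\mathcal E$ is the set $\{\phi\in T\mid e\in Y_\phi\}$. Let $P$ be the linear map which fixes the basis elements of type $T$ and sends the others to zero.

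Take $w$, $w'$ and $t$ from Lemma~\ref{lem:two}, and let $q\neq q'$ be the arities of $w$ and $w'$. These operations act on $B$ and satisfy the same identities there. We view $w$ as a linear map $\Q[B]^{\otimes q}\to\Q[B]$.

Call a basis tensor $e_1\otimes\dots\otimes e_q$ \emph{split} if there are proper subsets $T_1,\dots,T_q$ of $T$, with union $T$, such that $e_j\in Y_{T_j}$ for all $j$. We claim that $w$ maps every split tensor into $M$. Indeed, the induction hypothesis gives $\xi_j\in Z_{T_j}$ with $\pi(\xi_j)=e_j$. By (\ref{eq:ideal}), $w(\xi_1,\dots,\xi_q)\in Z_T$, and $\pi$ maps this element to $w(e_1,\dots,e_q)$.

Let $\xi=\sum_{b\in B}\xi(b)\,b$ belong to $Y_T$, and form the diagonal tensor
\[
\delta=\sum_{b\in B}\xi(b)\;b\otimes\dots\otimes b .
\]
Idempotence gives $w(\delta)=\xi$. For $\phi\in T$, the image of $\delta$ in $\Q[B/\bar\phi]^{\otimes q}$ is zero, because $\xi$ has total mass zero on each class of $\bar\phi$. The elements of $\mathcal E$ outside $Y_\phi$ have linearly independent images in $\Q[B/\bar\phi]$. It follows that every basis tensor occurring in $\delta$ has a factor in $Y_\phi$. This holds for every $\phi\in T$, so the types of the factors of such a tensor cover $T$.

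Let $P_j$ apply $P$ to the $j$th factor, and consider
\[
\delta'=\delta-\sum_{j=1}^qP_j\delta .
\]
If a basis tensor has exactly $l$ factors of type $T$, then its coefficient in $\delta'$ is $1-l$ times its coefficient in $\delta$. So every tensor occurring in $\delta'$ also occurs in $\delta$, and it has $l=0$ or $l\ge2$. If $l=0$, then the types of its factors are proper subsets covering $T$, so it is split. If $l\ge2$, write $T$ as a union of two proper subsets, assign these to two factors of type $T$, and assign $\emptyset$ to the others. Again the tensor is split. We conclude that $w(\delta')\in M$.

By Lemma~\ref{lem:two}, the element
\[
w(P_j\delta)=\sum_{b\in B}\xi(b)\,w(b,\dots,Pb,\dots,b)=\sum_{b\in B}\xi(b)\,t(Pb,b)
\]
does not depend on $j$. Call it $\zeta$. We have shown that $\xi-q\zeta\in M$. The same argument applies to $w'$, with the same $P$ and the same $t$, and gives $\xi-q'\zeta\in M$. Eliminating $\zeta$ yields $(q'-q)\,\xi\in M$, so $\xi\in M$. \qed
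\end{proof}

\begin{proof}[Theorem~\ref{thm:dec}]
By definition, $F_\theta=W_\theta+\sum_{\phi>\theta}F_\phi$. Downward induction on $\theta$ gives $F_\theta=\sum_{\phi\ge\theta}W_\phi$, so the spaces $W_\theta$ span $\Q^A$.

We prove that the sum is direct by induction on $|A|$. Suppose that $\sum_\phi u_\phi=0$, where $u_\phi\in W_\phi$ and not all summands vanish. Choose $\theta$ minimal with $u_\theta\ne0$, and let $T=\{\phi\in\Con(A)\mid\phi\not\le\theta\}$. Then $u_\theta\in\sum_{\phi\in T}F_\phi$. We claim that
\begin{equation}\label{eq:dist}
u_\theta\in\sum_{\phi\in T}F_{\theta\vee\phi}.
\end{equation}
This is immediate if $\theta$ is the equality relation. Otherwise $B=A/\theta$ is smaller than $A$ and inherits the cyclic operation, so Lemma~\ref{lem:lift} applies. The function $u_\theta$ annihilates $Z_T$. Regarded as a function on $B$, it therefore annihilates $\pi(Z_T)$, which contains $Y_T$. The annihilator of $Y_T$ is $\sum_{\phi\in T}F_{\bar\phi}$, and (\ref{eq:dist}) follows.

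For each $\phi\in T$ we have $\theta\vee\phi>\theta$. So $u_\theta\in W_\theta$ is orthogonal to the right-hand side of (\ref{eq:dist}), and in particular to itself. Hence $u_\theta=0$, a contradiction. \qed
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that the optimisation part of every tractable VCSP can be carried out by graph search, token moves, and additions and comparisons of costs. Linear programming remains in the analysis, through Theorem~\ref{thm:KKR}, but not in the algorithm. The new ingredient is Theorem~\ref{thm:dec}. It explains why the linear equations of the relaxation are no more complicated than a graph, even when the hard constraints encode Horn clauses or equations over finite groups.

The first assertion of Proposition~\ref{prop:error} does not mention costs, and its proof works for any finite algebra with an idempotent cyclic term operation. One may wonder whether it holds for minimal restrictions in general. The following example shows that it does not.

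\begin{example}\label{ex:adder}
Take Boolean variables $a_j,b_j,z_j,c_j,c'_j$ for $0\le j<l$, and one further variable $c_l=c'_l$. Impose two chains of full adders,
\[
a_j+b_j+c_j=z_j+2c_{j+1},\qquad a_j+b_j+c'_j=z_j+2c'_{j+1}\qquad(0\le j<l).
\]
Each of the eight tuples of each constraint occurs in a solution with $c=c'$, so these relations form a minimal restriction. In a consistent family, the means of the variables satisfy the same equations. Subtracting and working down from $j=l$ shows that $c_0$ and $c'_0$ have the same mean.

Now start from the uniform distributions, which are consistent, and put $\beta_j=2^{-j}/8$. In the $j$th primed constraint, move mass $\beta_j$ from $(a_j,b_j,c'_j)=(0,0,0)$ to $(0,0,1)$, and the same mass from $(1,0,0)$ to $(1,0,1)$. This raises the means of the incoming and outgoing carries by $2\beta_j$ and $\beta_j$, and leaves the other three means unchanged. Give $c'_j$ the mean $1/2+2\beta_j$ for $j<l$. Only one arc, at $c_l$, is then violated, and $\eta=2^{-l-1}$. Yet the means of $c_0$ and $c'_0$ differ by $1/4$, so the family is at constant distance from every consistent family.
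\end{example}

A finite idempotent algebra with no cyclic term operation has a subalgebra with a two-element quotient on which all operations are projections~\cite{BK12,BJ}. The preimages of all Boolean relations are then closed, and the example lifts to the algebra by choosing a representative of each of the two classes. Thus the error bound obeys a dichotomy of its own. For the algebras on the tractable side of the CSP dichotomy it is linear in $m$, and for all other finite idempotent algebras it is exponential.

Our running time is large, and we make no claim that the algorithm is practical. The bottleneck is the token procedure, which can be replaced by any method that achieves the guarantee of Proposition~\ref{prop:tokens}. That proposition shows that it suffices to maximise $\Lb(r^y)$ to constant additive accuracy over a polynomially bounded box. If an LP solver is admitted for this small-number problem, then the algorithm of Cohen, Lee and Song~\cite{CLS} gives an expected total of $O(m^{3.38})$ arithmetic operations, in addition to the feasibility tests and independently of the costs.

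Two questions remain open. First, we do not know whether every tractable finite-valued language can be solved in almost linear time. Sums of submodular functions on the five-element modular non-distributive lattice would be a natural test case. Second, our constants depend on the language through Theorem~\ref{thm:dec} and Lemma~\ref{lem:closure}. It would be interesting to find a combinatorial algorithm that is also polynomial in the size of the domain, for instance for $0$-extension when the orientable modular graph is part of the input.

\end{document}
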